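\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{indentfirst}

\allowdisplaybreaks

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathfrak e}

\begin{document}

\title[Mass Equidistribution in Half-Integral Weight]{Mass Equidistribution for Half-Integral Weight Newforms of Powerful Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, unconditionally and with a power saving, that the mass of holomorphic newforms of half-integral weight equidistributes on the modular surface as the level runs through high prime powers, and more generally through sufficiently powerful integers. The same holds for newforms for the Weil representation of a cyclic discriminant form. The proof rests on an exact extra symmetry of the mass and uses no $L$-functions. With the same symmetry, we show that a newform of level $p^n$ and root number $-1$, with $p$ odd and $n\geq 3$, has a non-vanishing quadratic twist whose discriminant is at most a constant times $p^{n/2+1}$.
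\end{abstract}

\maketitle

\section*{Introduction}
\noindent
Modular forms of half-integral weight carry the square roots of central values of quadratic twists in their Fourier coefficients. It is often best to regard them as modular forms of full level for a Weil representation, as in the theory of Jacobi forms \cite{EZ} and of Borcherds products \cite{Bor98}. For level four times an odd square-free integer, Zhang \cite{Zhang} gave an explicit isomorphism between the two kinds of forms. The pointwise norm of a vector-valued form lives on the fixed surface $X=\SL_2(\ZZ)\backslash\HH$, whatever the level is. One may therefore ask how the mass of a newform is distributed on $X$ when the level grows.

In integral weight this is a form of the quantum unique ergodicity problem of Rudnick and Sarnak \cite{RS}, and it is solved. Lindenstrauss \cite{Lin} and Soundararajan \cite{Sound} treated the eigenvalue aspect, and Holowinsky and Soundararajan \cite{HS} the weight aspect. The level aspect was raised by Kowalski, Michel and VanderKam \cite{KMV}. It was settled by Nelson \cite{Nel11} for square-free levels and by Nelson, Pitale and Saha \cite{NPS} in general, with a power saving for powerful levels; see \cite{GP} for locally uniform convergence. The proofs for holomorphic forms depend on Watson's triple product formula and on the multiplicativity of Fourier coefficients.

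Neither tool is available in half-integral weight. Lester and Radziwi\l\l\ \cite{LR} proved equidistribution at level $4$, in the weight and eigenvalue aspects, assuming the Generalized Riemann Hypothesis. We know of no unconditional result for individual holomorphic forms, and of none in the level aspect. The purpose of this paper is to prove one. Apart from a bounded power of $2$, let $h$ be the largest integer such that $h^2\prod_{p\mid N}p$ divides $N$. For a newform $f$ of weight $k$ and level $N$, with mass $\mm_f$ on $X$, and for a test function $\Psi$, we show that
\[
\int_X\Psi\,d\mm_f=\frac3\pi\int_X\Psi\,\frac{dx\,dy}{y^2}+O_{\Psi,\varepsilon}\big(\log(kN)\,h^{-\frac14+\varepsilon}\big)
\]
(Theorem \ref{Thm-Main}). For $N=4p^n$ with $p$ and $k$ fixed, the error is $O(N^{-1/8+\varepsilon})$. The same estimate holds for newforms for the Weil representation of $\ZZ/2m\ZZ$, and in particular for the Jacobi newforms of Skoruppa and Zagier \cite{SZ} (Theorem \ref{Thm-Weil}). In fixed weight, the pointwise norm converges to a constant uniformly on compact sets.

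The main point is an identity. After the mass is pushed forward to a level near $\sqrt N$, it becomes invariant under a translation with denominator $h$ (Theorem \ref{Thm-Sym}). This follows from the uniqueness of Whittaker models, applied to localized vectors of the kind used in \cite{Nel18} and \cite{HNS}. The invariance lets us replace the test function by a Hecke translate, which is small except near the cusp. There we adapt the idea of Soundararajan \cite{Sound} to the partial multiplicativity of the coefficients along squares.

The identity also improves the valence bound for the first non-zero coefficient by a factor of about $h$ (Theorem \ref{Thm-First}). Hence a newform of weight $2\kappa$, level $p^n$ and root number $-1$, with $p$ odd and $n\geq3$, has a non-vanishing central twist by a discriminant of size at most $\frac13(2\kappa+1)p^{\lfloor n/2\rfloor+1}$. For fixed $p$ this is the square root of the level. The general bound of Hoffstein and Kontorovich \cite{HK} is the level to the power $1+\varepsilon$.

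We do not solve the whole equidistribution problem. If $N$ is cube-free, as it is for the odd part of the levels in \cite{Zhang}, then $h=1$ and our method gives nothing. It also gives nothing when the level is fixed and the weight grows.

The paper is arranged as follows. Section 1 fixes the notation and recalls the facts we need from representation theory. We prove the extra symmetry in Section 2, bound the mass near the cusp in Section 3, and deduce equidistribution in Section 4. In Section 5 we pass to Weil representations, and in Section 6 we treat non-vanishing. The last section contains some examples.

\section{Preliminaries}
\noindent
We write $\tau=x+iy\in\HH$, $e(z)=e^{2\pi iz}$ and $q=e(\tau)$. The weight $k\in\frac12+\ZZ$ is positive. Unless other names are given, the entries of a matrix $A$ are $a,b,c,d$.

\subsection{Modular forms}
We follow Shimura \cite{Shi}. A pair $(A,\phi)$ acts by $(f|(A,\phi))(\tau)=\phi(\tau)^{-2k}f(A\tau)$. Put $\tilde A=(A,\sqrt{c\tau+d})$ for $A\in\SL_2(\QQ)$, and
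\[
A^*=\big(A,\nu(A)\sqrt{c\tau+d}\big),\qquad \nu(A)=\Big(\frac cd\Big)\varepsilon_d^{-1},\qquad A\in\Gamma_0(4).
\]
The map $A\mapsto A^*$ is a homomorphism, and $\Gamma(M)^*$ is normal in $\Mp_2(\ZZ)$ when $4\mid M$. We use the matrices
\[
S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad T^b=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad L^c=\begin{pmatrix}1&0\\c&1\end{pmatrix}.
\]

Let $\mathrm S(M,k,\chi)$ be the space of cusp forms on $\Gamma_0(M)$ with character $\chi$. Let $\mathcal S_k$ be the union over $M$ of the spaces of cusp forms for $\Gamma(M)^*$.

If a function $\varphi$ on $\HH$ is invariant under a congruence subgroup, let $\Av(\varphi)$ be its mean value on the quotient with respect to $dx\,dy/y^2$. This mean is unchanged when $\varphi$ is composed with an element of $\mathrm{GL}_2^+(\QQ)$. For $0\neq f\in\mathcal S_k$ put $\|f\|^2=\Av(y^k|f|^2)$. The \emph{mass} of $f$ is the probability measure $\mm_f$ on $X=\SL_2(\ZZ)\backslash\HH$ given by
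\[
\mm_f(\Psi)=\|f\|^{-2}\,\Av(\Psi\,y^k|f|^2).
\]
It is the normalized pushforward of the Petersson measure of $f$. Note that $\Av(\Psi)=\frac3\pi\int_X\Psi\,dx\,dy/y^2$.

\subsection{Pure forms}
The inverse image $G$ of $\SL_2(\QQ)$ in $\Mp_2(\mathbb R)$ acts unitarily on $\mathcal S_k$. We need the following standard facts; see \cite{Gel}, \cite{Wal} and, for the last one, also \cite{Szp}.

\begin{itemize}
\item[(R1)] The space $\mathcal S_k$ is an orthogonal direct sum of irreducible $G$-modules. Each irreducible submodule $\pi$ is a restricted tensor product $\otimes_p\pi_p$ of irreducible smooth genuine representations of the metaplectic covers of $\SL_2(\QQ_p)$.
\item[(R2)] The action $A\mapsto A^*$ of $\Gamma_0(4)$ on $\pi$ extends to the closure of $\Gamma_0(4)$ in $\SL_2(\hat\ZZ)$ and is a tensor product of local actions. These agree with the metaplectic actions up to scalars. On upper and lower triangular unipotent matrices they agree with the canonical lifts.
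\item[(R3)] For odd $\ell$, the vectors of $\pi_\ell$ fixed by $\SL_2(\ZZ_\ell)$ form a space of dimension at most one. Consequently every form in $\pi\cap\mathrm S(M,k,\chi)$ is an eigenform of $T(\ell^2)$ for all $\ell\nmid M$.
\item[(R4)] Fix a character $\psi$ of $\QQ_p$ with kernel $\ZZ_p$. For each $z\in\QQ_p^\times$, the linear forms $\lambda$ on $\pi_p$ with $\lambda(v|L^c)=\psi(zc)\lambda(v)$ for all $c\in\QQ_p$ form a space of dimension at most one.
\end{itemize}

We call $f\in\mathcal S_k$ \emph{pure} if it lies in an irreducible submodule. This is the precise sense in which our forms are eigenforms. The projections given by (R1) commute with the Hecke operators away from the level, so a form which spans its Hecke eigenspace is pure. Since $\mathrm{GL}_2^+(\QQ)$ normalizes $\SL_2(\QQ)$, the form $f(t\tau)$ is pure whenever $f$ is pure and $t\in\QQ_{>0}$.

\subsection{Levels and new forms}
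Let $N=\prod p^{n_p}$ be divisible by $4$, and define
\[
h=2^{\max(0,\lfloor(n_2-5)/2\rfloor)}\prod_{p\mid N,\ p>2}p^{\lfloor(n_p-1)/2\rfloor}.
\]
Put
\[
N_1=\prod_{p\mid h}p^{n_p},\qquad N_2=N/N_1,\qquad B=\prod_{p\mid h}p^{\lfloor n_p/2\rfloor},\qquad B_0=B/(2,B).
\]
Let $s=\prod_{p\mid h}p$ if $h$ is odd, and $s=4\prod_{p\mid h}p$ if $h$ is even. One checks prime by prime that
\begin{equation}\label{Eq-Div}
N_1=Bsh,\qquad s\mid B,\qquad B\mid sh,\qquad h\mid B_0,\qquad 4h\mid BN_2.
\end{equation}

Let $\Gamma=\Gamma_0(N_1)\cap\Gamma(N_2)$. We say that $f\in\mathcal S_k$ is \emph{new of level $N$} if the following two conditions hold.
\begin{itemize}
\item There is a character $\chi$ modulo $B$ with $f|A^*=\chi(d)f$ for all $A\in\Gamma$.
\item For each $p\mid h$ we have $\sum_{j\bmod p}f|(L^{jN/p})^*=0$.
\end{itemize}
The second condition says that the trace of $f$ to level $N/p$ vanishes. Nothing is required at the primes dividing $N_2$.

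For example, let $\chi$ be any character modulo $N$ with $\chi^2=1$. Then every form in $\mathrm S(N,k,\chi)$ orthogonal to the forms of level $N/p$, for all $p\mid h$, is new of level $N$. Both conditions are preserved by the projections in (R1), so the space of such forms has an orthogonal basis of pure forms.

\section{An Extra Symmetry}
\noindent
In this section $f$ is pure and new of level $N$, with character $\chi$, and $\pi$ is the irreducible module containing it. We assume $h>1$. Consider the subgroups
\begin{align*}
J&=\{A\in\Gamma(N_2)\colon a\equiv1\bmod B_0,\ c\equiv0\bmod sh\},\\
J'&=\{A\in J\colon c\equiv0\bmod Bh\}
\end{align*}
of $\Gamma_0(4)$. For $\xi\in\ZZ/B\ZZ$ and $A\in J$, put
\[
\psi_\xi(A)=\chi(d)\,e(\xi cd/N_1).
\]
The restriction of $\psi_\xi$ to $J'$ depends only on $\xi$ modulo $s$.

\begin{Lem}\label{Lem-Groups}
(1) The map $A\mapsto cd$ is a homomorphism from $J$ onto $sh\ZZ/N_1\ZZ\simeq\ZZ/B\ZZ$ with kernel $J\cap\Gamma$. In particular each $\psi_\xi$ is a character.

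(2) The group $\Gamma$ normalizes $J$, and $\psi_\xi(ACA^{-1})=\psi_{\xi d^2}(C)$ for $A\in\Gamma$ and $C\in J$.

(3) Let $\beta=N_2/h$. For $A\in J'$, the matrix $A_1=T^{-\beta}AT^\beta$ lies in $J'$. Moreover $\psi_\xi(A_1)=\psi_\xi(A)$ and $A_1^*=\widetilde{T^{-\beta}}A^*\widetilde{T^\beta}$.
\end{Lem}
\begin{proof}
For $A\in J$ we have $B\mid c$, $N_1\mid Bc$ and $a^2\equiv1\bmod B$. Hence $cd\equiv c/a\bmod N_1$. If $A''=AA'$, then $c''a-ca''=c'$, so
\[
\frac{c''}{a''}=\frac ca+\frac{c'}{aa''}\equiv\frac ca+\frac{c'}{a'}\mod N_1,
\]
because $aa''\equiv a'\bmod B$. The matrix $L^{N/B}$ maps to a generator. This proves (1).

For (2), conjugation by $A$ multiplies the lower left entry of $C$ by $d^2$ modulo $N_1$, and it preserves the diagonal entries modulo $B$.

For (3), we have
\[
A_1=\begin{pmatrix}a-\beta c&b+\beta(a-d)-\beta^2c\\c&d+\beta c\end{pmatrix}.
\]
Here $N_2Bh\mid c$, $B_0\mid a-d$ and $h\mid B_0$. So $A_1\in J'$, and $\beta c$ is divisible by $B$. This gives $\psi_\xi(A_1)=\psi_\xi(A)$.

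It remains to show that $\nu(A_1)=\nu(A)$, and we may assume $c\neq0$. By \eqref{Eq-Div}, $4h^2\mid c$. The character $\left(\frac c\cdot\right)$ is that of $\QQ(\sqrt c)$, so its conductor divides $c/h^2$, and hence divides $\beta c$. Also $4\mid\beta c$. Thus replacing $d$ by $d+\beta c$ changes neither $\left(\frac cd\right)$ nor $\varepsilon_d$.
\end{proof}

Let
\[
V_\xi=\{v\in\pi\colon v|A^*=\psi_\xi(A)v\text{ for all }A\in J\}.
\]
By Lemma \ref{Lem-Groups} (1), we can write $f=\sum_\xi f_\xi$ with $f_\xi\in V_\xi$, and the $f_\xi$ are mutually orthogonal. The matrix $L^{N/p}$ acts on $V_\xi$ by $e(\xi N_2/p)$. Since $f$ is new, $f_\xi=0$ unless $\xi$ is a unit. Define
\begin{equation}\label{Eq-Phi}
\Phi(\tau)=y^k\sum_\xi|f_\xi(\tau)|^2.
\end{equation}
By the orthogonality of characters, $\Phi$ is the average of the translates of $y^k|f|^2$ under $J$. In particular
\begin{equation}\label{Eq-Mass}
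\mm_f(\Psi)=\|f\|^{-2}\Av(\Psi\Phi).
\end{equation}

Write $\pi=\pi_h\otimes\pi^h$, where $\pi_h=\otimes_{p\mid h}\pi_p$. Let $\pi^0\subset\pi^h$ be the subspace fixed by the closure of $\Gamma(N_2)$ at the primes not dividing $h$. The character $\psi_\xi$ depends only on $A$ modulo $N_1$. By (R2), we therefore have $V_\xi=E_\xi\otimes\pi^0$ for a subspace $E_\xi\subset\pi_h$.

\begin{Lem}\label{Lem-Line}
If $\xi$ is a unit, then $\dim E_\xi\leq1$.
\end{Lem}
\begin{proof}
The space $E_\xi$ is a tensor product of subspaces $E_{\xi,p}\subset\pi_p$. On $E_{\xi,p}$, the matrices $L^c$ with $c\in(N/B)\ZZ_p$ act by $\psi(z_0c)$ for some $z_0\in N^{-1}\ZZ_p^\times$. The matrices $\mathrm{diag}(a,a^{-1})$ with $a\in1+B_0\ZZ_p$ act on it by scalars. For $z\in\QQ_p^\times$, let $\lambda_z$ span the space in (R4). It is enough to show that $\lambda_{z_0}$ is injective on $E_{\xi,p}$.

Suppose that $v\in E_{\xi,p}$ and $\lambda_{z_0}(v)=0$. If $z$ is outside
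\[
z_0+(B/N)\ZZ_p=z_0(1+B\ZZ_p),
\]
then $\lambda_z(v)=0$, because the two characters of $(N/B)\ZZ_p$ differ. Every element of $1+B\ZZ_p$ is the square of an element of $1+B_0\ZZ_p$. So for each remaining $z$, by (R4), $\lambda_z$ is proportional to the composite of $\lambda_{z_0}$ with one of the diagonal matrices above. Hence $\lambda_z(v)=0$ for all $z\neq0$.

It follows that, for any $c\in\QQ_p$, the vector $v|L^c-v$ vanishes in the coinvariants of the lower unipotent group for every character, the trivial one included. A vector in a smooth representation of $\QQ_p$ with this property is zero. So $v$ is fixed by all $L^c$, and also by $T^b$ for small $b$. These elements generate the whole metaplectic group, since the cover does not split. As $\pi_p$ is genuine, $v=0$.
\end{proof}

\begin{Thm}\label{Thm-Sym}
If $f$ is pure and new of level $N$, then $\Phi(\tau+N_2/h)=\Phi(\tau)$.
\end{Thm}
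\begin{proof}
Fix a unit $u$ modulo $s$, and let $U$ be the span of the $f_\xi$ with $\xi\equiv u\bmod s$. We may assume that one of these forms, say $f_{\xi_0}$, is non-zero. By Lemma \ref{Lem-Line} we have $f_{\xi_0}=v\otimes w$, where $v$ spans $E_{\xi_0}$ and $w\in\pi^0$.

Every unit modulo $B$ which is $1$ modulo $s$ is a square. So each $\xi\equiv u\bmod s$ equals $\xi_0d^2$ for some $A\in\Gamma$. By Lemma \ref{Lem-Groups} (2),
\[
f_{\xi_0}|A^*=\chi(d)f_\xi.
\]
Thus these $f_\xi$ all have the same norm. Moreover $A\in\Gamma(N_2)$, so $A^*$ maps $\pi_h\otimes w$ to itself. Using Lemma \ref{Lem-Line} again, we get
\[
U=E\otimes w,\qquad\text{where}\quad E=\bigoplus_{\xi\equiv u\bmod s}E_\xi.
\]

The characters of $J$ which extend $\psi_{\xi_0}|_{J'}$ are exactly the $\psi_\xi$ with $\xi\equiv u\bmod s$. Hence $E\otimes\pi^0$ is the full eigenspace of $J'$ in $\pi$ for the character $\psi_{\xi_0}$. By Lemma \ref{Lem-Groups} (3), it is stable under translation by $\beta=N_2/h$. At each prime $\ell\nmid h$ we have $\beta\in N_2\ZZ_\ell$, so this translation also maps $\pi_h\otimes w$ to itself. Therefore it preserves $U$.

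Translation is unitary for the Petersson product, and the $f_\xi$ form an orthogonal basis of $U$ with equal norms. So its matrix in this basis is unitary, and $\sum_{\xi\equiv u}|f_\xi(\tau)|^2$ has period $\beta$. Summing over $u$ finishes the proof.
\end{proof}

\section{The Mass Near the Cusp}
\noindent
For $z\in X$, let $\hgt(z)$ be the largest imaginary part of a point of $\HH$ above $z$. The coefficients of a form of half-integral weight are multiplicative only along squares. This is enough for a weak version of the estimate of Soundararajan \cite{Sound}, and the weak version has a short proof.

\begin{Lem}\label{Lem-Sums}
Let $g=\sum a(n)q^n\in\mathrm S(M,k,\chi)$ be an eigenform of $T(\ell^2)$ for all $\ell\nmid M$. Put $\Sigma(t)=\sum_{n\leq t}|a(n)|^2n^{1-k}$. Then for $t,Y\geq1$,
\[
\Sigma(t/Y)\ll\log(tM)\,Y^{-\frac14}\,\Sigma(t),
\]
with an absolute implied constant.
\end{Lem}
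\begin{proof}
Put $b(n)=a(n)n^{(1-k)/2}$, and let $\ell\nmid nM$ be prime. By \cite[Theorem 1.7]{Shi}, there are numbers $\lambda$ and $\eta$, with $|\eta|=\ell^{-1/2}$, such that
\[
b(\ell^2n)=(\lambda-\eta)b(n),\qquad b(\ell^4n)=\big(\lambda(\lambda-\eta)-\chi(\ell)^2\big)b(n).
\]
If $|\lambda-\eta|\leq\frac13$, then $|\lambda(\lambda-\eta)|\leq\frac49$. So in all cases
\begin{equation}\label{Eq-Two}
|b(\ell^2n)|^2+|b(\ell^4n)|^2\geq\tfrac19|b(n)|^2.
\end{equation}

Let $P=Y^{1/4}$. We may assume that $P\geq C\log(tM)$ for a large absolute constant $C$, since otherwise the claim is trivial. Sum \eqref{Eq-Two} over $n\leq t/Y$ and over the primes $\ell\in(P/2,P]$ not dividing $nM$. At most $\log(tM)/\log(P/2)$ primes in this interval divide $nM$, so each $n$ is counted $\gg P/\log P$ times on the right. On the left all indices are at most $t$, and each occurs at most $\log t/\log(P/2)$ times. The lemma follows.
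\end{proof}

\begin{Prop}\label{Prop-Cusp}
Let $4\mid M$, and let $f\neq0$ be a pure cusp form for $\Gamma(M)^*$. Then for $Y\geq2$,
\[
\mm_f(\{z\colon\hgt(z)>Y\})\ll\log(kMY)\,Y^{-\frac14},
\]
with an absolute implied constant.
\end{Prop}
\begin{proof}
For a series $g=\sum a(n)q^n$, with $\Sigma$ as in Lemma \ref{Lem-Sums}, put $W(t)=t^{k-2}e^{-4\pi t/M}$ and
\[
I_g(Y)=\int_Y^\infty\sum_n|a(n)|^2e^{-4\pi ny/M}y^{k-2}\,dy=\int_0^\infty W(t)\,\Sigma(t/Y)\,dt.
\]
For $A\in\SL_2(\ZZ/M\ZZ)$, choose a lift to $\SL_2(\ZZ)$ and put $g_A(\tau)=(f|\tilde A)(M\tau)$. By Parseval's identity, for $Y\geq1$ the mass above height $Y$ is $\sum_AI_{g_A}(Y)$ times a constant independent of $Y$.

Each $g_A$ is a pure form for $\Gamma_1(M^2)^*$. Write $g_A=\sum_\chi g_{A,\chi}$ with $g_{A,\chi}\in\mathrm S(M^2,k,\chi)$. The group $\Gamma_0(M^2)$ permutes the $g_A$ up to scalars of modulus one. Averaging over it gives
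\[
\sum_AI_{g_A}(Y)=\sum_A\sum_\chi I_{g_{A,\chi}}(Y).
\]
The mass above height $1$ is at most $1$. So it suffices to prove that $I_g(Y)\ll\log(kMY)Y^{-1/4}I_g(1)$ for each $g=g_{A,\chi}$.

By (R3), Lemma \ref{Lem-Sums} applies to $g$. It gives the required bound for the part of the integral with $t\leq t_0=M(k+\log Y)$. For $t>t_0$ we have $\Sigma(t/Y)\leq\Sigma(t/2)$ and
\[
W(t)=2^{k-2}e^{-2\pi t/M}W(t/2)\leq Y^{-1}W(t/2).
\]
So this part contributes at most $2Y^{-1}I_g(1)$.
\end{proof}

\section{The Equidistribution Theorem}
\noindent
For a function $\Psi$ on $X$, let
\[
(T_n\Psi)(z)=\sum_{ad=n}\sum_{b\bmod d}\Psi\Big(\frac{az+b}d\Big).
\]
M\"obius inversion gives
\begin{equation}\label{Eq-Mobius}
\sum_{j\bmod h}\Psi\Big(\tau+\frac jh\Big)=\sum_{a\mid h}\mu(a)\,(T_{h/a}\Psi)(ah\tau).
\end{equation}

\begin{Lem}\label{Lem-Hecke}
Let $\Psi\in C_c^\infty(X)$ and $\Psi_0=\Psi-\Av(\Psi)$. Then
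\[
|(T_n\Psi_0)(z)|\ll_{\Psi,\varepsilon}n^\varepsilon\min\Big(n,\ n^{\frac34}+\sqrt{n\,\hgt(z)}\Big).
\]
\end{Lem}
\begin{proof}
The first bound holds because $\Psi_0$ is bounded. For the second, expand $\Psi_0$ in Hecke--Maass cusp forms and unitary Eisenstein series \cite{Iwa}. The coefficients decay faster than any power of the spectral parameter. The cusp forms are bounded, and the Eisenstein series are $O(\hgt(z)^{1/2})$, with constants polynomial in the spectral parameter. The eigenvalues of $T_n$ are $O(n^{1/2+7/64+\varepsilon})$ on cusp forms \cite{KS} and $O(n^{1/2+\varepsilon})$ on the Eisenstein series.
\end{proof}

\begin{Thm}\label{Thm-Main}
Let $f\neq0$ be pure and new of level $N$ and weight $k\in\frac12+\ZZ$. Then for every $\Psi\in C_c^\infty(X)$ and every $\varepsilon>0$,
\[
\mm_f(\Psi)=\frac3\pi\int_X\Psi\,\frac{dx\,dy}{y^2}+O_{\Psi,\varepsilon}\big(\log(kN)\,h^{-\frac14+\varepsilon}\big).
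\]
\end{Thm}
\begin{proof}
We may assume $h>1$ and $\|f\|=1$. We have to bound $\mm_f(\Psi_0)$, which equals $\Av(\Psi_0\Phi)$ by \eqref{Eq-Mass}.

By Theorem \ref{Thm-Sym}, this mean is unchanged if $\Psi_0(\tau)$ is replaced by $\Psi_0(\tau+jN_2/h)$. Since $N_2$ is prime to $h$ and $\Psi_0$ has period $1$, averaging over $j$ and using \eqref{Eq-Mobius} gives
\begin{align*}
\mm_f(\Psi_0)&=\frac1h\sum_{a\mid h}\mu(a)\,\Av\big((T_{h/a}\Psi_0)(ah\tau)\,\Phi(\tau)\big)\\
&=\frac1h\sum_{a\mid h}\mu(a)\sum_\xi\|f_\xi\|^2\,\mm_{g_{a,\xi}}(T_{h/a}\Psi_0).
\end{align*}
Here $g_{a,\xi}(\tau)=f_\xi(\tau/ah)$, and the inner sum is over the $\xi$ with $f_\xi\neq0$.

Each $g=g_{a,\xi}$ is a pure form for $\Gamma(4ahN)^*$, and $ah\leq N$. Let $n=h/a$. We split $X$ into dyadic ranges of the height and apply Lemma \ref{Lem-Hecke} and Proposition \ref{Prop-Cusp}. This gives
\[
\mm_g(|T_n\Psi_0|)\ll n^\varepsilon\log(kN)\Big(n^{\frac34}+\sum_{2^i\leq n}\sqrt{n2^i}\,2^{-\frac i4}\Big)\ll n^{\frac34+\varepsilon}\log(kN).
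\]
Since $\sum_\xi\|f_\xi\|^2=1$, summing over $a\mid h$ proves the theorem.
\end{proof}

\section{Modular Forms for Weil Representations}
\noindent
Let $D$ be a discriminant form of odd signature, with quadratic form $Q$ and level $N$. Let $\rho=\rho_D$ be its Weil representation on $\CC[D]$, normalized as in \cite{Bor98} and \cite{Zhang}. It is unitary for the standard product $\langle\cdot,\cdot\rangle$ and has finite image. We have $\rho(\tilde T)\ee_\gamma=e(Q(\gamma))\ee_\gamma$, and $\rho(\tilde S)$ is a multiple of the Fourier transform. There is a quadratic character $\chi_D$ modulo $N$ such that
\begin{equation}\label{Eq-Gamma0}
\rho(\tilde A)\ee_\gamma=\nu(A)^{2k}\chi_D(d)\,e(bd\,Q(\gamma))\,\ee_{d\gamma},\qquad A\in\Gamma_0(N);
\end{equation}
see \cite[Section 5]{Bor00} and \cite{Str}.

Let $\mathcal S(k,\rho)$ be the space of cusp forms $F=\sum F_\gamma\ee_\gamma$ with $F|\tilde A=\rho(\tilde A)F$ for all $A\in\SL_2(\ZZ)$. We call $F$ \emph{pure} if all its components lie in one irreducible submodule of $\mathcal S_k$. The function $y^k\langle F,F\rangle$ is defined on $X$.

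We first give a substitute at powerful level for the passage to scalar-valued forms in \cite{Zhang}. For $p\mid h$ put $\Pi_p=\sum_{j\bmod p}\rho(\widetilde{L^{jN/p}})$, which is a self-adjoint operator. Call $w\in\CC[D]$ a \emph{new vector} if $\Pi_pw=0$ for all $p\mid h$, and if there is a character $\chi$ modulo $B$ with $\rho(\tilde A)w=\nu(A)^{2k}\chi(d)w$ for all $A\in\Gamma$.

\begin{Lem}\label{Lem-Frame}
Let $W\subset\CC[D]$ be a subrepresentation generated by new vectors, and let $F\in\mathcal S(k,\rho)$ be pure with values in $W$. Then there are linear combinations $f_i$ of the components of $F$, each pure and new of level $N$, such that $y^k\langle F,F\rangle$ is the average of the translates of $y^k\sum_i|f_i|^2$ under $\SL_2(\ZZ)$.
\end{Lem}
\begin{proof}
Let $w_i$ be new vectors generating $W$. Define an operator $R$ on $W$ by letting $Rv$ be the average of $\sum_i\langle v,gw_i\rangle\,gw_i$ over all $g$ in the image of $\rho$. It is positive definite and commutes with $\rho$. So the vectors $v_i=R^{-1/2}w_i$ are again new, and the average of $\sum_i|\langle gv,v_i\rangle|^2$ is $\langle v,v\rangle$ for every $v\in W$.

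Put $f_i=\langle F,v_i\rangle$. Then $f_i|\tilde A=\langle\rho(\tilde A)F,v_i\rangle$, and all the assertions follow.
\end{proof}

From now on let $D=\ZZ/2m\ZZ$ with $Q(\gamma)=u\gamma^2/4m$, where $u$ is prime to $2m$. Then $N=4m$. For $p\mid h$, the subgroup $H_p$ of order $p$ is isotropic and $H_p^\perp=pD$. Call a function on $D$ \emph{$p$-old} if it is supported on $pD$ and invariant under $H_p$. The $p$-old vectors form a subrepresentation. Let $W$ be the orthogonal complement of all $p$-old vectors, for all $p\mid h$. We call $F$ \emph{primitive} if it takes its values in $W$.

\begin{Lem}\label{Lem-Cyclic}
The representation $W$ is generated by new vectors.
\end{Lem}
\begin{proof}
Write $D=D_h\oplus D'$, where $D_h$ is the sum of the $p$-components $D_p$ with $p\mid h$. Let $H\subset D_h$ be the subgroup of order $s_0=s/(2,s)$. It is isotropic, since $s_0^2\mid m$. Let $C$ be the span of the $\ee_\gamma$ with $\gamma\in H\oplus D'$.

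By \eqref{Eq-Gamma0}, a matrix $A\in\Gamma$ acts on $C$ as $\nu(A)^{2k}$ times an operator which depends only on $d$ modulo $s$. So $C$ has a basis of eigenvectors for $\Gamma$, with characters $\nu^{2k}\chi$ and $\chi$ defined modulo $s$. Recall that $s\mid B$.

The operator $\rho(\tilde S)^{-1}\Pi_p\rho(\tilde S)$ is $p$ times the restriction of functions to $pD$. For $w\in C$, the function $\rho(\tilde S)^{-1}w$ is invariant under $s_0D_h$, which contains $H_p$. Its restriction to $pD$ is therefore $p$-old, and so $\Pi_pw$ is $p$-old. Hence the orthogonal projections of the above eigenvectors to $W$ are new vectors.

It remains to show that the projection of $C$ generates $W$. The representation $\rho$ is the tensor product of the Weil representations of the $D_p$, and the spaces $C$ and $W$ decompose accordingly. By the Chinese remainder theorem we may work with a single $D_p$. If $p\nmid h$, the local factor of $C$ is all of $\CC[D_p]$.

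So let $p\mid h$. Let $W'$ be the subrepresentation of the local factor of $W$ which is orthogonal to all translates of $\CC[H\cap D_p]$. Applying $\tilde S$ and the powers of $\tilde T$, we see that every $v\in W'$ has sum zero over each set of the form
\[
\{\gamma\in\gamma_0+s_0D_p\colon Q(\gamma)=Q(\gamma_0)\}.
\]
If $\gamma_0$ generates $D_p$, its norm determines it up to sign, and its class modulo $s_0D_p$ determines the sign. So this set is $\{\gamma_0\}$, and $v$ is supported on $pD_p$. The same holds for $\rho(\tilde S)v\in W'$, which means that $v$ is invariant under $H_p$. Thus $v$ is $p$-old, and so $v=0$.
\end{proof}

\begin{Thm}\label{Thm-Weil}
Let $D=\ZZ/2m\ZZ$ be as above, and let $F\in\mathcal S(k,\rho_D)$ be pure and primitive, with $\int_Xy^k\langle F,F\rangle\,dx\,dy/y^2=1$. Then for every $\Psi\in C_c^\infty(X)$,
\[
\int_X\Psi\,y^k\langle F,F\rangle\,\frac{dx\,dy}{y^2}=\frac3\pi\int_X\Psi\,\frac{dx\,dy}{y^2}+O_{\Psi,\varepsilon}\big(\log(kN)\,h^{-\frac14+\varepsilon}\big).
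\]
\end{Thm}
\begin{proof}
By Lemmas \ref{Lem-Frame} and \ref{Lem-Cyclic}, the measure on the left is a convex combination of the masses $\mm_{f_i}$. Apply Theorem \ref{Thm-Main}.
\end{proof}

\begin{Rmk}\label{Rmk-Jacobi}
The primitive forms always have an orthogonal basis of pure forms. For $u=-1$, the theta decomposition identifies $\mathcal S(k,\rho_D)$ with the space of Jacobi cusp forms of weight $k+\frac12$ and index $m$ \cite{EZ}. The forms with $p$-old values correspond to the image of the index raising operator $U_p$. The Jacobi newform attached by Skoruppa and Zagier \cite{SZ} to an elliptic newform of level $m$ is orthogonal to these images and spans its Hecke eigenspace. So it is primitive and pure, and Theorem \ref{Thm-Weil} applies to it.
\end{Rmk}

\begin{Cor}\label{Cor-Uniform}
Fix $k$ and $\delta>0$. Let $F=\sum_\gamma\sum_{n\in Q(\gamma)+\ZZ}a(\gamma,n)q^n\ee_\gamma$ run through forms as in Theorem \ref{Thm-Weil}, with $N\to\infty$ and $h\geq(\log N)^{4+\delta}$. Then $y^k\langle F,F\rangle\to3/\pi$ uniformly on compact subsets of $\HH$. Moreover, for fixed $t,y>0$ and a fixed integer $j\neq0$,
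\[
\sum_\gamma\sum_{n\leq t}|a(\gamma,n)|^2\to\frac3\pi\,\frac{(4\pi t)^k}{\Gamma(k+1)},\qquad
\sum_{\gamma,n}a(\gamma,n+j)\overline{a(\gamma,n)}\,e^{-4\pi ny}\to0.
\]
\end{Cor}
\begin{proof}
The $L^2$-norm of $F$ on a fixed compact set is bounded. By Cauchy's formula, $F$ and $F'$ are locally bounded, independently of $\dim\CC[D]$. So the functions $y^k\langle F,F\rangle$ are equicontinuous on compact sets, and weak convergence implies uniform convergence.

Now take Fourier coefficients in $x$. The $j$-th coefficient gives the second limit. The constant term gives $\sum|a(\gamma,n)|^2e^{-4\pi ny}\to\frac3\pi y^{-k}$ for all $y>0$. The first limit then follows from the continuity theorem for Laplace transforms.
\end{proof}

\section{Non-Vanishing of Coefficients and of Quadratic Twists}
\noindent
The valence formula shows that a non-zero form for $\Gamma(N)^*$ has, at some cusp, a non-zero coefficient of $q^{n/N}$ with $n\leq kN/12$. For pure new forms, Theorem \ref{Thm-Sym} gains a factor of about $h$.

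\begin{Thm}\label{Thm-First}
Let $f\neq0$ be pure and new of level $N$. Then there are $A\in\SL_2(\ZZ)$ and an integer $n$ prime to $h$ with
\[
n\leq\frac{kN}{12h}\prod_{p\mid h}\frac{p+1}{p-1}
\]
such that $q^{n/N}$ occurs in $f|\tilde A$. Likewise, such a power $q^{n/N}$ occurs in some component of every non-zero pure primitive $F\in\mathcal S(k,\rho_D)$.
\end{Thm}
\begin{proof}
The second statement follows from the first by Lemmas \ref{Lem-Frame} and \ref{Lem-Cyclic}. For the first we may assume $h>1$.

Suppose that the entry $c$ of $A$ is prime to $h$, and let $p\mid h$. The matrix $AT^{N/p}A^{-1}$ lies in $J\cap\Gamma(4)$, and $\psi_\xi$ takes the value $e(-\xi c^2N_2/p)$ on it. This value is not $1$ when $\xi$ is a unit. Therefore $\sum_{j\bmod p}f|\tilde A\tilde T^{jN/p}=0$. So only powers $q^{n/N}$ with $n$ prime to $h$ occur in $f|\tilde A$. Let $n_1$ be the least $n$ which occurs for some such $A$.

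For any $A\in\SL_2(\ZZ)$, let $\omega(A)$ be the least exponent of $q$ in the series $f_\xi|\tilde A$. Then $\log\Phi(A\tau)=-4\pi\omega(A)y+O(\log y)$ as $y\to\infty$. Each $f_\xi$ is a combination of translates of $f$ under $J$, and left multiplication by $J$ preserves the condition $(c,h)=1$. Hence
\[
\omega(A)\geq n_1/N\qquad\text{if }(c,h)=1.
\]

Now let $A'\in\SL_2(\ZZ)$ have first column $(a',hc)$ with $(c,h)=1$. Choose $j$ with $a'\equiv jN_2c\bmod h$, and put $a=(a'-jN_2c)/h$. Then $(a,c)=1$. If $A\in\SL_2(\ZZ)$ has first column $(a,c)$, then
\[
T^{jN_2/h}A=A'\begin{pmatrix}h^{-1}&*\\0&h\end{pmatrix}.
\]
By Theorem \ref{Thm-Sym} we get $\omega(A')=h^2\omega(A)$. So $f|\tilde A'$ vanishes at $\infty$ to order at least $h^2n_1/N$.

These matrices $A'$ make up a proportion $h^{-1}\prod_{p\mid h}\frac{p-1}{p+1}$ of $\SL_2(\ZZ/N\ZZ)$. By the valence formula, the average over this group of the order at $\infty$ of the translates of $f$ is at most $k/12$. This gives the bound for $n_1$.
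\end{proof}

\begin{Cor}\label{Cor-Twist}
Let $p$ be an odd prime and $n\geq3$. Let $g$ be a newform of weight $2\kappa$ on $\Gamma_0(p^n)$ with root number $-1$. Then there is a fundamental discriminant $\Delta<0$ with $\left(\frac\Delta p\right)=1$ such that
\[
L(g\otimes\chi_\Delta,\kappa)\neq0\qquad\text{and}\qquad|\Delta|\leq\frac{2\kappa+1}3\,p^{\lfloor n/2\rfloor+1}.
\]
\end{Cor}
\begin{proof}
Put $m=p^n$. Let $\phi$ be the Jacobi newform of weight $\kappa+1$ and index $m$ attached to $g$ in \cite{SZ}. Its coefficients $c(\Delta',\gamma)$ are indexed by negative integers $\Delta'\equiv\gamma^2\bmod4m$, and they belong to the power $q^{|\Delta'|/4m}$ in the associated form of weight $k=\kappa+\frac12$.

Here $N/h=4p^{\lfloor n/2\rfloor+1}$ and $\frac{p+1}{p-1}\leq2$. By Remark \ref{Rmk-Jacobi} and Theorem \ref{Thm-First}, $c(\Delta',\gamma)\neq0$ for some $\Delta'$ which is prime to $p$ and satisfies the stated bound.

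Write $\Delta'=\Delta l^2$ with $\Delta$ fundamental. Then $\gamma\equiv l\gamma_0\bmod2m$ for some $\gamma_0$ with $\gamma_0^2\equiv\Delta\bmod4m$. By the Hecke relations at the primes dividing $l$, the number $c(\Delta',\gamma)$ is a multiple of $c(\Delta,\gamma_0)$. So $c(\Delta,\gamma_0)\neq0$. By \cite[Section II.4, Corollary 1]{GKZ}, for a fundamental discriminant prime to $m$ the number $|c(\Delta,\gamma_0)|^2$ is a non-zero multiple of $L(g\otimes\chi_\Delta,\kappa)$.
\end{proof}

\section{Some Examples}
\noindent
We first check Theorem \ref{Thm-Sym} by hand on unary theta series. Let $p$ be odd, let $t\geq2$, and let $\chi$ be a primitive odd character modulo $p^t$. The form
\[
f=\sum_{n\in\ZZ}\chi(n)\,n\,q^{n^2}
\]
has weight $\frac32$ and level $N=4p^{2t}$. Here $B=p^t$, $h=p^{t-1}$ and $N_2=4$. Expanding $\chi$ in additive characters writes $f$ as a combination of the series
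\[
g_a=\sum_{n\in\ZZ}e(an/p^t)\,n\,q^{n^2},\qquad p\nmid a.
\]
By Poisson summation, the Fricke involution sends $g_a$ to a multiple of $\sum_{n\equiv a\bmod p^t}nq^{n^2}$. So the non-zero $f_\xi$ are multiples of the $g_a$, and the spaces $U$ in the proof of Theorem \ref{Thm-Sym} are spanned by the $g_a$ with $a$ in a fixed class modulo $p$.

Translation by $4/h$ multiplies the $n$-th term by $e(4n^2/p^{t-1})$, which depends only on $n$ modulo $p^{t-1}$. It therefore sends $g_a$ to a combination of the $g_{a+pb}$, as the theorem predicts.

Next we take a newform of weight $2$, level $3^5$ and root number $-1$. The bound in Corollary \ref{Cor-Twist} is $27$. So at least one of its twists by
\[
\Delta=-8,\ -11,\ -20,\ -23
\]
has a non-zero central value. The valence formula alone gives a bound of about $121$. For level $3^n$ the two bounds are $3^{\lfloor n/2\rfloor+1}$ and $3^n/2$.

Finally, purity cannot be dropped. Let $m=p^n$ with $p$ odd and $h>9$, and let $k$ be large. The primitive forms make up a space of dimension asymptotic to $(1-p^{-2})km/12$. Theorem \ref{Thm-First} involves at most $2km/3h$ independent coefficients. So there are non-zero primitive forms for which all of these coefficients vanish, and no such form is pure.

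\vskip 0.5 cm

\end{document}
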